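\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}

\title{Special values of Poincaré series:\\ Apollonian packings and Schottky groups}
\author{Claude}
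\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\zeta_\cP(s)$ be the sum of the $s$-th powers of the radii in an Apollonian packing of a disk of radius $R$. We show that its meromorphic extension satisfies $\zeta_\cP(n)=(-R)^n$ for the integers $-4\leqslant n\leqslant 2$, and that $\zeta_\cP'(0)=\log R$, whatever the shape of the packing. For each remaining negative integer, we reduce the same formula to the non-vanishing of an explicit determinant in the odd values of the Riemann zeta function.

We also prove that the Poincaré series of any complex Schottky group of rank $g\geqslant2$ equals $1/(1-g)$ at zero, as was known over non-Archimedean fields. The next Taylor coefficient yields a Kronecker limit formula involving the Arakelov Green function and the renormalized volume.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

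The Hausdorff dimension of the limit set of a non-elementary geometrically finite Kleinian group is the abscissa of convergence of its Poincaré series (\cite{Pat}, \cite{Sul}). This number is almost never known in closed form. The meromorphic extension of the series can be much simpler at other points. Dang and Rivière \cite{DR} discovered that, on a closed negatively curved surface, its value at $0$ is the inverse of the Euler characteristic, and Chaubet \cite{Cha} treated surfaces with boundary. Dang and Mehmeti \cite{DM} obtained the value $1/(1-g)$ for Schottky groups of rank $g\geqslant2$ over non-Archimedean fields.

These results concern groups acting on a plane or on a tree. This paper is about special values for groups acting on hyperbolic three-space. Our main object is the Apollonian gasket, for which we find a whole series of them.

Let $\cP$ be an Apollonian packing bounded by a circle of radius $R$, and set
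$$\zeta_\cP(s):=\sum_{D} r_D^{\,s},$$
where $D$ runs over the disks of $\cP$ inside the bounding circle and $r_D$ is the radius of $D$. This is the $L$-function of the packing (\emph{cf.} \cite[\S~3.1]{Kon}). Its abscissa of convergence is the Hausdorff dimension $\delta=1.3056\ldots$ of the gasket \cite{Boy}, and its behavior at $\delta$ is governed by the counting theorem of Kontorovich and Oh \cite{KO}. Recently, Edwards \cite{Edw} wrote this series as an integral of an Eisenstein series and continued it by the spectral theorem, with applications to counting. Since the gasket has zero area \cite{KS}, one has $\zeta_\cP(2)=R^2$. To our knowledge, no other value had been computed.

For $j\geqslant2$, let
\begin{equation}\label{phi}
\varphi_j:=\frac{\sqrt\pi\,\Gamma(j-\frac12)\,\zeta(2j-1)}{\Gamma(j)\,\zeta(2j)}\ \in\ \Q^\times\cdot\frac{\zeta(2j-1)}{\pi^{2j-1}},
\end{equation}
where $\zeta$ is the Riemann zeta function. Our main result is the following.

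\begin{mainthm}[Theorems \ref{negative}, \ref{derivative}, \ref{one} and Lemma \ref{regular}]\label{main}
For every bounded Apollonian packing $\cP$, the meromorphic extension of $\zeta_\cP$ to $\C$ has the following properties.
\begin{enumerate}
\item[(i)] For $n=2,1,0,-1,-2,-3,-4$, it is holomorphic at $n$, and
$$\zeta_\cP(n)=(-R)^n.$$
\item[(ii)] One has $\zeta_\cP'(0)=\log R$.
\item[(iii)] For each $k\geqslant0$ there is an explicit non-zero polynomial $\mathcal D_k$ over $\Q$, independent of $\cP$, such that the conclusion of (i) holds for $n=-k$ whenever $\mathcal D_k(\varphi_2,\dots,\varphi_{k+1})\neq0$.
\end{enumerate}
\end{mainthm}

In the sense of zeta regularization, the packing thus contains one disk, the sum of its radii is $-R$, and their product is $R$. For the integral packing of the unit disk with curvatures $2,2,3,3,6,6,6,6,11,\dots$, the sum of the curvatures is $-1$ and the sum of their squares is $1$.

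We have not proved the non-vanishing in (iii) for all $k$. It follows from the standard conjecture that $\pi,\zeta(3),\zeta(5),\dots$ are algebraically independent. Under this conjecture, $\zeta_\cP(n)=(-R)^n$ for \emph{every} integer $n\leqslant2$.

Let us describe the proof. Up to similarity, bounded packings are parametrized by a point $\tau$ of the modular curve, so $R^{-s}\zeta_\cP(s)$ is a modular function $Z(\tau,s)$. It appears as a boundary value of a Poincaré series of Laplace eigenfunctions on $\Hy^3$. The general continuation theorem of Guillarmou and Mazzeo \cite{GM} does not directly apply to this series, as noted in \cite{Edw}, and we need precise information in the cusp. We therefore construct the extension with a transfer operator. At $s=-k$, the eigenvalue equation forces $(\im\tau)^kZ$ to be polyharmonic, so that $Z$ is a linear combination of $k$ classical Eisenstein series and a constant. The key point is that each cusp of the gasket lies between \emph{two} disks. The symmetry exchanging them imposes $k+1$ linear conditions on the constant Fourier coefficient of $Z$, and the constant $(-1)^k$ satisfies them. The point $s=1$ is the bottom of the continuous spectrum and needs a different argument. Kelmer, Kontorovich and Lutsko \cite{KKL} proved that the symmetry group of the packing has a single discrete eigenvalue. We show that it also has no resonant state at this threshold.

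\medskip

We next return to the setting of \cite{DM}. Let $\Gamma\subset\PSL_2(\C)$ be non-elementary, torsion-free and convex cocompact, with domain of discontinuity $\Omega\neq\emptyset$. Put $X=\Omega/\Gamma$ and $P_{x,y}(s)=\sum_{\gamma\in\Gamma}e^{-sd(x,\gamma y)}$ for $x,y\in\Hy^3$. Given a conformal metric on $X$, lifted to $e^{\omega}|dz|$ on $\Omega$, set $[z,w]:=|z-w|e^{(\omega(z)+\omega(w))/2}$.

\begin{mainthm}[Theorem \ref{kleinian}]\label{second}
Assume that $X$ is connected, of genus $g$. This holds for every Schottky group of rank $g\geqslant 2$.
\begin{enumerate}
\item[(i)] (Special value) The extension of $P_{x,y}$ is holomorphic at $0$, and $P_{x,y}(0)=1/(1-g)$.
\item[(ii)] (Kronecker limit formula) Endow $X$ with the Arakelov metric. Let $\mathsf g$ be the Arakelov Green function, with singularity $-\log|z-w|$, and let $V$ be the corresponding renormalized volume of $\Hy^3/\Gamma$. For $z,w\in\Omega$ in distinct orbits, one has near $s=0$, after meromorphic extension,
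$$\sum_{\gamma\in\Gamma}[z,\gamma w]^{-2s}=\frac1{1-g}+s\left(2\mathsf g(z,w)+\frac{V+\pi(1-g)}{\pi(1-g)^2}\right)+O(s^2).$$
\end{enumerate}
\end{mainthm}

Together with \cite[Theorem 2]{DM}, part (i) shows that the value at zero is constant on the whole moduli space of Schottky groups over $\Z$. Part (ii) should be compared with the formulas of Manin \cite{Man}, which express Green functions of divisors of degree zero by series over $\Gamma$ when the limit set has dimension less than one. Here there is no restriction on the dimension. The connectedness of $X$ is needed: already for Fuchsian surface groups, $P_{x,y}(0)$ depends on $x$ and $y$ (Example \ref{fuchsian}). We derive Theorem \ref{second} from the scattering theory of Graham and Zworski \cite{GZ}.

\subsection*{Structure of the manuscript}
Section \ref{s1} introduces the Poincaré series of the Apollonian packing. In Section \ref{s2} we extend it meromorphically and describe it in the cusp. Section \ref{s3} treats the non-positive integers, and Section \ref{s4} the point $s=1$. Section \ref{s5}, which is independent of the others, contains the proof of Theorem \ref{second}.

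\section{Apollonian packings and Poincaré series}\label{s1}

In this section we reduce to a single packing and attach to it a family of Laplace eigenfunctions.

\subsection{The strip packing}

We write points of $\Hy^3$ as $(z,h)$, with $z=x+iy$ and $h>0$. Throughout Sections \ref{s1}--\ref{s4},
$$t:=h^2,\qquad w:=y+\tfrac12,\qquad \varrho:=\sqrt{w^2+h^2},\qquad \nabla^2:=\partial_x^2+\partial_y^2,$$
and $\Delta=-h^2(\partial_h^2+\nabla^2)+h\partial_h$ is the hyperbolic Laplacian.

Let $\cP_0$ be the Apollonian packing generated by $D_0=\{y>0\}$, $D_1=\{y<-1\}$ and the disks of radius $1/2$ centered at $-i/2$ and $1-i/2$. We view it as a family of disjoint open disks of the Riemann sphere. The Coxeter polyhedron
$$\Pi:=\{0\leqslant x\leqslant\tfrac12,\quad y\geqslant-\tfrac12,\quad |z|^2+h^2\geqslant1\}$$
is a fundamental domain for the group $G$ generated by the reflections in its four walls, and $G$ preserves $\cP_0$ (see \emph{e.g.} \cite[\S~2.1]{KKL}). The group $G$ contains $\PSL_2(\Z)$. It also contains the group $A$ generated by $z\mapsto z+1$ and by the half-turn $\iota(z)=-i-z$, which exchanges $D_0$ and $D_1$.

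Every bounded Apollonian packing $\cP$ is similar to the image of $\cP_0$ under $z\mapsto1/(z-\tau)$ for some $\tau=x+iy\in D_0$. This map sends $\partial D_0$ and $\partial D_1$ to circles of radii $1/(2y)$ and $1/(2y+2)$. It sends a bounded disk $D\in\cP_0$ of center $c_D$ to a disk of radius $r_D/(|\tau-c_D|^2-r_D^2)$. Hence $\zeta_\cP(s)=R^sZ(\tau,s)$, where
\begin{equation}\label{Z}
Z(\tau,s):=\Big(\frac y{y+1}\Big)^s+\sum_{D\in\cP_0\text{ bounded}}\Big(\frac{2y\,r_D}{|\tau-c_D|^2-r_D^2}\Big)^s.
\end{equation}
The series converges for $\re s\geqslant2$, since the disks of $\cP$ have finite total area. Two Möbius maps sending $\tau$ to $\infty$ differ by a similarity, so $Z(\cdot,s)$ is $\PSL_2(\Z)$-invariant.

\subsection{A Poincaré series of planes}

For $D\in\cP_0$, let $d_D$ be the signed distance to the hyperbolic plane spanned by $\partial D$, counted negatively on the side of $D$. Put $b_D=\sinh d_D$. Then
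$$b_{D_0}=-\frac yh,\qquad b_{D_1}=\frac{y+1}h,\qquad b_D=\frac{|z-c_D|^2+h^2-r_D^2}{2r_Dh}\quad(D\text{ bounded}).$$
Let $\phi_s(b):=(b+\sqrt{1+b^2})^{1-s}/\sqrt{1+b^2}$, so that $\phi_s(\sinh d)=e^{(1-s)d}/\cosh d$. On functions of $d=d_D$ one has $\Delta=-\partial_d^2-2\tanh d\,\partial_d$, whence $\Delta\phi_s(b_D)=s(2-s)\phi_s(b_D)$. For $\re s\geqslant2$, we define
\begin{equation}\label{F}
F_s:=\sum_{D\in\cP_0}\phi_s(b_D)=\phi_s(b_{D_0})+\phi_s(b_{D_1})+h^s\Phi_s(z,t).
\end{equation}
Here
\begin{equation}\label{kernel}
\Phi_s(z,t)=\sum_{D\text{ bounded}}r_D^s\,k_s(z,t;c_D,r_D^2),\qquad k_s(z,t;c,q):=\frac{2^s(Q+S)^{1-s}}{S},
\end{equation}
with $Q=|z-c|^2+t-q$ and $S=\sqrt{Q^2+4qt}$. The function $F_s$ is $G$-invariant and satisfies $\Delta F_s=s(2-s)F_s$. A sum over the planes of the packing is also the starting point of \cite{Edw}.

The pairs $p_D:=(c_D,r_D^2)$ belong to
$$W:=\{(c,q)\in\C\times\R:\ -1\leqslant\im c\leqslant0,\ 0\leqslant q\leqslant\tfrac14\},$$
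on which $A$ acts through the first coordinate. The kernel $k_s$ is smooth on $U\times W$, where
$$U:=\{(z,t):t>0\}\cup\{(z,0):|w|>1\}.$$
Note that $U$ contains the closure of $\Pi$ in $\C\times\R_{\geqslant0}$.

A function $u=h^s\Psi(z,t)$ satisfies $\Delta u=s(2-s)u$ if and only if
\begin{equation}\label{pde}
\nabla^2\Psi+4t\,\partial_t^2\Psi+4s\,\partial_t\Psi=0.
\end{equation}
If moreover $\Psi$ is smooth up to $t=0$, with Taylor series $\sum_jf_j(z)t^j$, then
\begin{equation}\label{recursion}
\nabla^2f_{j-1}=-4j(s+j-1)f_j\qquad(j\geqslant1).
\end{equation}

\begin{defi}
Let $n\leqslant1$ be an integer. A $G$-invariant solution of $\Delta u=n(2-n)u$ is \emph{$n$-admissible} if $\Psi=h^{-n}u$ extends to a smooth function of $(z,t)\in U$ such that, as $\varrho\to\infty$,
\begin{equation}\label{growth}
\partial_{x,y}^\alpha\partial_t^j\Psi=O(\varrho^{1-2n-|\alpha|-2j+\e})\qquad\text{for all }\alpha,\ j\text{ and }\e>0.
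\end{equation}
\end{defi}

\section{Meromorphic extension}\label{s2}

The goal of this section is to extend $\Phi_s$ to $s\in\C$ while keeping control of it in the cusp. We follow the standard method of transfer operators. The contribution of the cusp is isolated by a Taylor expansion, as in Mayer's work on the Gauss map \cite{May}.

\subsection{A transfer operator}

\begin{lem}\label{tails}
Let $n_0\geqslant1$ be an integer. Let $a_l^\pm$, $l\geqslant0$, be entire functions with values in a Banach space, such that $\|a_l^\pm(s)\|\leqslant C(s)(n_0/2)^l$ with $C$ locally bounded. Then
$$\sum_{\pm}\sum_{n\geqslant n_0}\sum_{l\geqslant0}a_l^\pm(s)\,n^{-2s-l}$$
extends meromorphically to $\C$, with at most simple poles, all in $\frac12\Z$. On compact subsets of $\C\setminus\frac12\Z$ it is $O(C(s)n_0^{1-2\re s})$, uniformly in $n_0$.
\end{lem}

\begin{proof}
The sum is $\sum_{\pm,l}a_l^\pm(s)\zeta(2s+l,n_0)$. On such a compact set, the Hurwitz zeta function satisfies $\zeta(2s+l,n_0)=O(n_0^{1-2\re s-l})$, uniformly in $l$ and $n_0$.
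\end{proof}

The $A$-translates of the disk $\{|c|\leqslant1/\sqrt2\}$ cover the strip $\{-1\leqslant\im c\leqslant0\}$. We may therefore fix a smooth function $\chi\geqslant0$, compactly supported in $\{|c|<3/4\}$, such that $\sum_{a\in A}\chi(ac)=1$ on this strip.

Let $\cB_m$ be the space of $A$-invariant $C^m$ functions on $W$. We measure tangent vectors to $W$ with the $A$-invariant norm $|dc|+|dq|$, and put $\|g\|_m=\sum_{j\leqslant m}\sup\|D^jg\|$. For $\re s\geqslant2$, let
$$\nu_s(g):=\sum_{D\text{ bounded}}r_D^s\,\chi(c_D)\,g(p_D).$$
For any function $f$ on $W$ for which the sums converge absolutely, one then has
\begin{equation}\label{unfold}
\sum_{D\text{ bounded}}r_D^sf(p_D)=\nu_s\Big(\sum_{a\in A}f\circ a\Big).
\end{equation}

\begin{prop}\label{nu}
For each $M>0$ there exists $m$ such that $\nu_s$ extends to a meromorphic function on $\{\re s>-M\}$ with values in the dual of $\cB_m$.
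\end{prop}

\begin{proof}
Put $N(c,q)=|c|^2-q$. The involution $z\mapsto-1/z$ acts on disks with $N>0$ by $J(c,q)=(-\bar c/N,\,q/N^2)$. Let $W'\subset W$ be the set where $N>0$ and $|c|<\frac34N$. On $W'$ one has $N>16/9$, and $J(W')\subset W$. Writing $J=(c^*,q^*)$, we compute
$$dc^*=\frac{\bar c^2\,dc+q\,d\bar c-\bar c\,dq}{N^2},\qquad dq^*=\frac{(N+2q)\,dq-4q\re(\bar c\,dc)}{N^3}.$$
Consequently, on $W'$,
\begin{equation}\label{contraction}
\|DJ\|\leqslant\max\Big(\frac{N+2q}{N^2}+\frac{4q|c|}{N^3},\ \frac{|c|}{N^2}+\frac{N+2q}{N^3}\Big)<0.96.
\end{equation}
Moreover $J=O(|c|^{-1})$, and all derivatives of $J$ are $O(|c|^{-2})$.

If $f$ is a $C^m$ function on $W$ with compact support in $\{|c|<3/4\}$, let $f^\sharp$ be the $C^m$ function equal to $N^{-s}f\circ J$ on $W'$ and to $0$ elsewhere. For $\re s>1/2$, set
$$L_sg:=\sum_{a\in A}(\chi g)^\sharp\circ a.$$
The involution fixes $D_0$ and exchanges $D_1$ with the disk centered at $-i/2$. It permutes the remaining disks, all of which have $N>0$. By \eqref{unfold}, for $\re s\geqslant2$,
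\begin{equation}\label{renewal}
\nu_s(g)-\nu_s(L_sg)=2^{-s}\chi(-i/2)\,g(-i/2,1/4).
\end{equation}
It remains to extend $(I-L_s)^{-1}$.

By \eqref{contraction} and the decay of $DJ$, we can choose $m>2M+1$ such that, for all $p\in W$,
\begin{equation}\label{quarter}
\sum_{a\in A,\ ap\in W'}N(ap)^M\|DJ(ap)\|^m\leqslant\tfrac14.
\end{equation}
Fix a smooth function $\chi_0(c)$ equal to $1$ near $0$ and compactly supported in $\{|c|<3/4\}$. Write $\chi g=\chi_0Tg+e$, where $Tg$ is the Taylor polynomial of degree $m-1$ of $\chi g$ at $(0,0)$. This gives a decomposition $L_s=L_s'+L_s''$.

The operator $L_s'$ has finite rank. If $f$ is $\chi_0$ times a monomial, then for large $|n|$ the function $f^\sharp(c+n,q)$ is $|n|^{-2s}$ times a convergent power series in $1/n$. Hence $L_s'$ is meromorphic on $\C$ by Lemma \ref{tails}.

Next, $\|D^je(p)\|\leqslant C\|g\|_m|p|^{m-j}$ for $j\leqslant m$. The derivatives of $e^\sharp$ of order at most $m$ are therefore $O(|c|^{-2\re s-m}\|g\|_m)$. So the series defining $L_s''$ converges in operator norm for $\re s>-M$, and after removing finitely many terms its norm is at most $1/4$. In each removed term, the only contribution not bounded by a multiple of $\|g\|_{m-1}$ is $N^{-s}((\chi D^mg)\circ J)(DJ)^{\otimes m}$. By \eqref{quarter},
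$$\|L_s''g\|_m\leqslant\tfrac12\|g\|_m+C_s\|g\|_{m-1}.$$
The inclusion $\cB_m\subset\cB_{m-1}$ is compact. Hence $I-\lambda L_s''$ is semi-Fredholm for all $\lambda\in[0,1]$, and so it is Fredholm of index $0$.

Thus $I-L_s$ is a meromorphic family of Fredholm operators whose polar parts have finite rank. It is invertible for large real $s$, because $N>16/9$ gives $\|L_s\|\to0$. By the meromorphic Fredholm theorem \cite{GS}, its inverse is meromorphic, and we conclude by \eqref{renewal}.
\end{proof}

\subsection{Behavior in the cusp}

\begin{prop}\label{Phi}
The map $s\mapsto\Phi_s$ extends to a meromorphic function on $\C$ with values in $C^\infty(U)$. Each of its Laurent coefficients at an integer $n$ satisfies \eqref{growth}.
\end{prop}

\begin{proof}
By \eqref{unfold}, we have $\Phi_s(z,t)=\nu_s(K_s(z,t;\cdot))$, where
$$K_s(z,t;p)=\sum_{n\in\Z}\big(k_s(z+n,t;p)+k_s(\iota z+n,t;p)\big).$$
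By periodicity, we may assume that $|x|\leqslant1$ and that $p$ lies in a fixed compact set. Give $z-c$, $t$, $q$ the weights $1$, $2$, $2$. Then $k_s$ is homogeneous of degree $-2s$, and it is real-analytic near every point where $Q>0$ and $t,q\geqslant0$.

Take $n_0=\lceil C(1+\varrho)\rceil$ with $C$ large. For $|n|\geqslant n_0$, we factor out $|n|^{-2s}$ and expand in powers of $(z-c)/n$, its conjugate, $t/n^2$ and $q/n^2$. Lemma \ref{tails} applies to the result and to its derivatives. This shows that $K_s$ is meromorphic, with values in $C^\infty(U\times W)$. It also shows that, away from $\frac12\Z$, these terms contribute $O(\varrho^{1-2\re s-|\alpha|-2j})$ to $\|\partial_{x,y}^\alpha\partial_t^jK_s\|_m$ when $\varrho$ is large. For each of the $O(\varrho)$ remaining terms, $Q$ is comparable to $\varrho^2$, so homogeneity gives the same total bound.

The first assertion now follows from Proposition \ref{nu}. The second follows from Cauchy's formula on an arbitrarily small circle around the integer.
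\end{proof}

Comparing \eqref{Z} with \eqref{kernel}, we find that for $y>1/2$,
\begin{equation}\label{ZPhi}
y^{-s}Z(\tau,s)=(y+1)^{-s}+2^{s-1}\Phi_s(\tau,0).
\end{equation}
Every $\PSL_2(\Z)$-orbit meets $\{y>1/2\}$. So $Z(\tau,s)$ is meromorphic on $\C$ for every $\tau\in D_0$, and so is $\zeta_\cP$. The Laurent coefficients of $Z$ at an integer are smooth, $\PSL_2(\Z)$-invariant, and grow at most polynomially as $y\to\infty$, together with all their derivatives. We call such functions \emph{moderate}.

The invariance of $F_s$ and its eigenvalue equation persist under continuation. The first two terms in \eqref{F} are entire, so we obtain:

\begin{cor}\label{leading}
If $\Phi_s$ has a pole at an integer $n\leqslant1$, with leading coefficient $\Phi_*$, then $h^n\Phi_*$ is $n$-admissible.
\end{cor}

The next lemma records the symmetry between the two sides of the cusp.

\begin{lem}\label{parity}
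There is a holomorphic function $H_s$ on the unit disk, depending meromorphically on $s\in\C$, such that for $y>1/2$,
$$\int_0^1y^{-s}Z(x+iy,s)\,dx=(y+1)^{-s}+w^{1-2s}H_s(w^{-2}).$$
\end{lem}

\begin{proof}
We have $k_s(z,0;c,q)=2(|z-c|^2-q)^{-s}$. Put $\beta=\im c+\frac12$, and note that $\iota$ changes $\beta$ into $-\beta$. For $\re s\geqslant2$,
$$\int_0^1K_s(z,0;c,q)\,dx=\frac{2\sqrt\pi\,\Gamma(s-\frac12)}{\Gamma(s)}\,w^{1-2s}\sum_\pm\Big(\Big(1\pm\frac\beta w\Big)^2-\frac q{w^2}\Big)^{\frac12-s}.$$
Since $|\beta|+\sqrt q\leqslant1$, the last sum is an even holomorphic function of $1/w$ on the unit disk. We apply $\nu_s$ and use \eqref{ZPhi}.
\end{proof}

\section{Special values at non-positive integers}\label{s3}

In this section $k\geqslant0$ is an integer. We first prove two uniqueness statements, one on the modular curve and one on $\Hy^3$, and then evaluate $Z$ at $-k$.

\subsection{A combinatorial lemma}

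Consider the polynomials
\begin{equation}\label{poly}
p(y)=c_0y^k+\sum_{j=1}^kc_j\big(y^{k+1+j}+X_{j+1}\,y^{k-j}\big).
\end{equation}
Such a polynomial is odd in $w=y+\frac12$ if and only if the coefficients of $w^0,w^2,\dots,w^{2k}$ vanish. These are $k+1$ linear equations in $c_0,\dots,c_k$.

\begin{defi}
Let $\mathcal D_k\in\Q[X_2,\dots,X_{k+1}]$ be the determinant of this system. We say that $k$ is \emph{regular} if $\mathcal D_k(\varphi_2,\dots,\varphi_{k+1})\neq0$, with $\varphi_j$ as in \eqref{phi}.
\end{defi}

\begin{lem}\label{regular}
The polynomial $\mathcal D_k$ is non-zero for every $k$. The integers $0,1,2,3,4$ are regular.
\end{lem}

\begin{proof}
The polynomials of degree at most $2k+1$ which are odd in $w$ are the sums $\sum_{i\leqslant k}a_ie_i$, where $e_i=(2y+1)y^i(y+1)^i$. If $X_2=\dots=X_{k+1}=0$, an odd polynomial of the form \eqref{poly} is divisible by $y^k$, so it is a multiple of $e_k$. It has no term in $y^{k+1}$, whereas the coefficient of $y^{k+1}$ in $e_k$ is $k+2$. So it vanishes, and $\mathcal D_k(0)\neq0$.

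Now let $X_j=\varphi_j$. To four decimal places,
$$\varphi_2=1.7446,\qquad\varphi_3=1.2008,\qquad\varphi_4=0.9859,\qquad\varphi_5=0.8599.$$
A polynomial $\sum a_ie_i=\sum p_my^m$ has the form \eqref{poly} if and only if $p_{k+1}=0$ and $p_{k-j}=\varphi_{j+1}p_{k+1+j}$ for $1\leqslant j\leqslant k$. For $i=0,\dots,4$, the coefficients of $y^i,\dots,y^{2i+1}$ in $e_i$ are
$$(1,2),\quad(1,3,2),\quad(1,4,5,2),\quad(1,5,9,7,2),\quad(1,6,14,16,9,2).$$
We check that all the $a_i$ vanish.

For $k=0$, the equation is $2a_0=0$. For $k=1$, the equations are $3a_1=0$ and $a_0=2\varphi_2a_1$.

For $k=2$, they give $a_1=-2a_2$, $a_0=2\varphi_3a_2$ and $(5\varphi_2-4\varphi_3+2)a_2=0$. The last factor is $5.9\ldots$

For $k=3$, they give $a_2=-a_3$, $a_0=2\varphi_4a_3$, $a_1=(7\varphi_3-4\varphi_4)a_3$ and $(7\varphi_2-21\varphi_3+12\varphi_4+1)a_3=0$. The last factor is $-0.17\ldots$

For $k=4$, they give $a_0=2\varphi_5a_4$, $a_1=(9\varphi_4-4\varphi_5)a_4$, $2a_2=-9a_3-6a_4$, and
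$$(\tfrac92+2\varphi_3)a_3=3a_1-(3+16\varphi_3)a_4,\qquad(17+7\varphi_2)a_3=2a_1-(12+14\varphi_2)a_4.$$
The first of these reads $a_3=(-0.85\ldots)a_4$, and the second $a_3=(-0.87\ldots)a_4$. Hence $a_3=a_4=0$.
\end{proof}

\subsection{Two vanishing results}

\begin{prop}\label{rigid}
Let $k$ be regular, and let $f$ be a moderate function such that $(\nabla^2)^{k+1}(y^kf)=0$ for $y>1/2$. Assume that, for large $y$, the mean $\int_0^1y^kf\,dx$ is a Laurent series in odd powers of $w$. Then $f=0$.
\end{prop}

\begin{proof}
We use the identity of operators
$$y^{k+2}(\nabla^2)^{k+1}y^k=\prod_{j=0}^k\big(y^2\nabla^2-j(j+1)\big).$$
Indeed, by Bol's lemma $\partial_z^{k+1}$ intertwines the actions of $\SL_2(\R)$ of weights $-k$ and $k+2$, and similarly for $\partial_{\bar z}^{k+1}$. The left side is thus an invariant differential operator, hence a polynomial in $y^2\nabla^2$. Both sides multiply $y^a$ by $\prod_{j=0}^k(a+j)(a-1-j)$.

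It follows that $f=\sum_{j=0}^kf_j$, where $f_j$ is moderate and $y^2\nabla^2f_j=j(j+1)f_j$. The Fourier expansion of $f_j$ gives $f_j=\alpha_jy^{j+1}+\beta_jy^{-j}+O(e^{-y})$. Recall that the Eisenstein series of $\PSL_2(\Z)$ satisfies
$$E(\tau,j+1)=y^{j+1}+\varphi_{j+1}y^{-j}+O(e^{-y})\qquad(j\geqslant1),$$
where the first two terms form its mean in $x$ (see \cite[Chapter 3]{Iwa} for both facts). For $j\geqslant1$, the function $f_j-\alpha_jE(\cdot,j+1)$ tends to $0$ in the cusp, so it vanishes by the maximum principle. For $j=0$, Green's formula on a truncated fundamental domain gives $\alpha_0=0$, and then $f_0$ is constant.

The mean of $y^kf$ is therefore of the form \eqref{poly}, with $X_j=\varphi_j$, $c_0=f_0$ and $c_j=\alpha_j$. It is odd in $w$ and $k$ is regular, so all the $c_j$ vanish.
\end{proof}

\begin{prop}\label{dirichlet}
Let $u=h^{-k}\Psi$ be $(-k)$-admissible. If $\Psi(z,0)=0$ for $y>1/2$, then $u=0$.
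\end{prop}

\begin{proof}
By $\iota$-invariance, $\Psi(z,0)=0$ whenever $|w|>1$. By \eqref{recursion}, the coefficients $f_1,\dots,f_k$ of $\Psi$ vanish too. Hence $v:=t^{-k-1}\Psi=h^{-k-2}u$ is smooth on $U$. Moreover $v=O(\varrho^{-1+\e})$. This follows directly from \eqref{growth} where $|w|\leqslant h$, and from \eqref{growth} and Taylor's formula in $t$ where $|w|\geqslant h$.

The function $v$ satisfies \eqref{pde} with $s=k+2$. This means that $v(z,|\xi|^2)$ is a Euclidean harmonic function of $(x,w,\xi)\in(\R/\Z)\times\R\times\R^{2k+4}$ on the region $\varrho>1$. So is $\varrho^{-2k-3}$. As $v$ tends to $0$ at infinity, the maximum principle gives $|v|\leqslant C\varrho^{-2k-3}$ for $\varrho\geqslant2$.

Thus $|u|\leqslant Ch^{k+2}(1+\varrho)^{-2k-3}$ on $\Pi$, and $u$ tends to $0$ outside compact subsets of $\Pi$. By $G$-invariance, $|u|$ attains its maximum on $\Hy^3$. Since $\Delta u=-k(k+2)u$, the strong maximum principle gives $u=0$.
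\end{proof}

\subsection{The special values}

\begin{thm}\label{negative}
If $k$ is regular, then $\Phi_s$ and $Z(\tau,s)$ are holomorphic at $s=-k$, and $Z(\tau,-k)=(-1)^k$ for all $\tau$.
\end{thm}

\begin{proof}
For $y>1/2$, set
$$\Psi_s:=\Phi_s+h^{-s}\phi_s(b_{D_1})=\Phi_s+\frac{\big(y+1+\sqrt{(y+1)^2+t}\big)^{1-s}}{\sqrt{(y+1)^2+t}}.$$
This function is smooth up to $t=0$ and satisfies \eqref{pde}. Let $f_j(s)$ be its Taylor coefficients in $t$. By \eqref{ZPhi} and \eqref{recursion},
\begin{equation}\label{iterated}
\begin{aligned}
f_0(s)&=2^{1-s}y^{-s}Z(\cdot,s),\\
(\nabla^2)^{k+1}f_0(s)&=(-4)^{k+1}(k+1)!\;s(s+1)\cdots(s+k)\,f_{k+1}(s).
\end{aligned}
\end{equation}

Suppose that $\Phi_s$ has a pole of order $l\geqslant1$ at $-k$. Let $\Phi_*\neq0$ and $Z_*$ be the coefficients of $(s+k)^{-l}$ in $\Phi_s$ and $Z$. We multiply \eqref{iterated} by $(s+k)^l$ and let $s\to-k$. This gives $(\nabla^2)^{k+1}(y^kZ_*)=0$. In the same way, Lemma \ref{parity} shows that the mean of $y^kZ_*$ is $w^{1+2k}$ times a power series in $w^{-2}$. By Proposition \ref{rigid}, $Z_*=0$, so $\Phi_*(z,0)=0$ for $y>1/2$. Corollary \ref{leading} and Proposition \ref{dirichlet} now give $\Phi_*=0$, a contradiction.

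So $\Phi_s$ is holomorphic at $-k$. Let $f:=Z(\cdot,-k)-(-1)^k$. By \eqref{iterated}, $(\nabla^2)^{k+1}(y^kf)=0$. By Lemma \ref{parity},
$$\int_0^1y^kf\,dx=(\tfrac12+w)^k-(\tfrac12-w)^k+w^{1+2k}H_{-k}(w^{-2}),$$
which is odd in $w$. Proposition \ref{rigid} gives $f=0$.
\end{proof}

\begin{thm}\label{derivative}
One has $\partial_sZ(\tau,0)=0$ for all $\tau$. Equivalently, $\zeta_\cP'(0)=\log R$.
\end{thm}

\begin{proof}
Since $\phi_0(b)=1+b/\sqrt{1+b^2}$, the function
$$F_0-2=\Phi_0-\frac y{\sqrt{y^2+t}}+\frac{y+1}{\sqrt{(y+1)^2+t}}$$
is $0$-admissible. It vanishes for $t=0$ and $y>1/2$, by \eqref{ZPhi} and the equality $Z(\cdot,0)=1$. By Proposition \ref{dirichlet}, $F_0=2$. In the notation of the previous proof, this means that $\Psi_0=1+y/\sqrt{y^2+t}$, so $f_1(0)=-1/(2y^2)$.

Put $Z':=\partial_sZ(\cdot,0)$. Differentiating the relation $\nabla^2f_0(s)=-4sf_1(s)$ at $s=0$ gives
$$\nabla^2(2Z'-2\log2y)=2/y^2,$$
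that is, $\nabla^2Z'=0$. In Lemma \ref{parity}, the equality $Z(\cdot,0)=1$ forces $H_0=0$. Hence
$$\int_0^1Z'\,dx=\log\frac{w-\frac12}{w+\frac12}+w\,(\partial_sH_s)|_{s=0}(w^{-2}).$$
This is odd in $w$, so $Z'=0$ by Proposition \ref{rigid} with $k=0$.
\end{proof}

\section{The special value at one}\label{s4}

We now prove that there is no non-zero $1$-admissible function. As in \cite{KKL}, we cut $\Pi$ along the plane spanned by $\partial D_0$. An eigenvalue count is not enough at the threshold, so we compare the energies of the two pieces directly.

\subsection{A weighted Poincaré inequality}

Let $T:=\{(x,\eta):0\leqslant x\leqslant\frac12,\ \eta\geqslant\sqrt{1-x^2}\}$. Put $\eta_0:=\sqrt3/2$ and $dm:=\eta^{-3}dx\,d\eta$. In this section, $\nabla=(\partial_x,\partial_\eta)$.

\begin{lem}\label{poincare}
If $g$ is a real $C^1$ function on $T$ with $\int_Tg\,dm=0$, then $\int_T|\nabla g|^2dx\,d\eta\geqslant2\eta_0\int_Tg^2dm$.
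\end{lem}

\begin{proof}
First let $g$ be any function on $\Sigma=[0,\frac12]\times[\eta_0,\infty)$. Let $\bar g(\eta)$ be its mean in $x$, and let $a=\bar g(2\eta_0)$. The integrals of $|\eta-2\eta_0|\eta^{-3}$ over $[\eta_0,2\eta_0]$ and over $[2\eta_0,\infty)$ both equal $1/(4\eta_0)$. The Cauchy--Schwarz and Wirtinger inequalities therefore give
$$\int_\Sigma(\bar g-a)^2dm\leqslant\frac1{4\eta_0}\int_\Sigma(\partial_\eta g)^2,\qquad\int_\Sigma(g-\bar g)^2dm\leqslant\frac1{4\pi^2\eta_0^3}\int_\Sigma(\partial_xg)^2.$$
Adding these, we get $\int_\Sigma(g-a)^2dm\leqslant\frac1{4\eta_0}\int_\Sigma|\nabla g|^2$.

The map $(x,\eta)\mapsto(x,\eta+\sqrt{1-x^2}-\eta_0)$ sends $\Sigma$ onto $T$, preserves area and does not decrease $\eta$. It is a shear of slope at most $1/\sqrt3$, so pulling back by it at most doubles the Dirichlet integral. Hence, for $g$ on $T$, we have $\inf_a\int_T(g-a)^2dm\leqslant\frac1{2\eta_0}\int_T|\nabla g|^2$. When $g$ has mean zero, the infimum is attained at $a=0$.
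\end{proof}

\subsection{Absence of a threshold resonance}

\begin{prop}\label{threshold}
Every $1$-admissible function is zero.
\end{prop}

\begin{proof}
Let $u=h\Psi$ be $1$-admissible; we may assume it is real. We use the coordinates $(r,x,\eta)$ defined by $y=-\eta\tanh r$ and $h=\eta\sech r$, so that $r=d_{D_0}$. The metric becomes $dr^2+\cosh^2r\,(dx^2+d\eta^2)/\eta^2$, and
$$\Pi=\{(x,\eta)\in T,\ r\leqslant r(\eta)\},\qquad\tanh r(\eta)=\frac1{2\eta}\leqslant\frac1{\sqrt3}.$$
Let $f:=u\cosh r=\eta\Psi$. The equation $\Delta u=u$ says that the vector field $(\eta^{-2}\partial_rf,\ \sech^2r\,\nabla f)$ has zero Euclidean divergence.

By $G$-invariance, $u$ has zero normal derivative on the walls of $\Pi$. The flux of the vector field through the three walls lying over $\partial T$ is therefore zero. On the fourth wall $r=r(\eta)$, the condition $\partial_yu=0$ reads $\partial_rf+\frac12\partial_\eta f=f\tanh r$. The outward flux there is $\eta^{-2}(\partial_rf+\frac12\partial_\eta f)\,dx\,d\eta=\frac12f\,dm$. Set
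$$B(f,g):=\int_\Pi\big(\eta^{-2}\partial_rf\,\partial_rg+\sech^2r\,\nabla f\cdot\nabla g\big)dr\,dx\,d\eta-\frac12\int_T(fg)|_{r=r(\eta)}\,dm.$$
By \eqref{growth}, on $\Pi$ we have $f=O(\eta^\e)$, $\nabla f=O(\eta^{-1+\e})$ and $\partial_rf=O(\eta^\e\sech r)$. So we may integrate by parts with no contribution from infinity, and we obtain $B(f,f)=B(f,1)=0$.

Let $g=f-a$, where the constant $a$ is chosen so that $g_0:=g|_{r=0}$ has $m$-mean zero. Then
\begin{equation}\label{nonpositive}
B(g,g)=a^2B(1,1)=-\tfrac12a^2m(T).
\end{equation}
Write $B(g,g)=B_-+B_+$, where $B_-$ is the integral over $\{r\leqslant0\}$. We bound the two parts from below.

For a function $q$ on $[0,L]$ and $0\leqslant\theta<1/L$, one has
$$\int_0^Lq'^2-\theta q(L)^2\geqslant\frac{(q(L)-q(0))^2}L-\theta q(L)^2\geqslant-\frac{\theta}{1-\theta L}\,q(0)^2.$$
We apply this with $L=r(\eta)$ and $\theta=1/(2\eta)$. Then $\theta L\leqslant3^{-1/2}\operatorname{artanh}(3^{-1/2})<0.381$, so
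$$B_+\geqslant-0.81\int_Tg_0^2\,dm.$$

For $r\leqslant0$ one has $(1+\tanh r)^2\leqslant\sech^2r$, hence $((1+\tanh r)q^2)'\leqslant q'^2+2q^2\sech^2r$. So every bounded function $q$ on $(-\infty,0]$ satisfies
$$q(0)^2\leqslant\int_{-\infty}^0(q'^2+2q^2\sech^2r)\,dr.$$
Let $\tilde g$ be obtained from $g$ by subtracting, for each $r\leqslant 0$, its $m$-mean. Using $\eta^{-2}\geqslant\eta_0\eta^{-3}$ and Lemma \ref{poincare}, we get
$$B_-\geqslant\eta_0\int_T\int_{-\infty}^0\big((\partial_r\tilde g)^2+2\tilde g^2\sech^2r\big)dr\,dm\geqslant\eta_0\int_Tg_0^2\,dm.$$

Since $\eta_0>0.86$, these two bounds and \eqref{nonpositive} force $a=0$ and $g_0=0$. Then $B_+\geqslant0$, so $B_-=0$. Thus $f$ vanishes on $\Pi\cap\{r\leqslant0\}$, and $u=0$ by real-analyticity.
\end{proof}

\begin{thm}\label{one}
The function $Z(\tau,s)$ is holomorphic at $s=1$, and $Z(\tau,1)=-1$ for all $\tau$.
\end{thm}

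\begin{proof}
By Corollary \ref{leading} and Proposition \ref{threshold}, $\Phi_s$ has no pole at $1$. The function
$$F_1=h\Big(\Phi_1+\frac1{\sqrt{y^2+t}}+\frac1{\sqrt{(y+1)^2+t}}\Big)$$
is then itself $1$-admissible, so it vanishes. Evaluating $F_1/h$ at $t=0$ and using \eqref{ZPhi}, we get $(Z(\tau,1)+1)/y=0$.
\end{proof}

Since $\zeta_\cP(s)=R^sZ(\tau,s)$, and $\zeta_\cP(2)=R^2$ by \cite{KS}, this completes the proof of Theorem \ref{main}.

\begin{rem}
Here is a numerical illustration, which plays no role in the proof. The packing with root quadruple $(-1,2,2,3)$ has $76$ inner disks of curvature $\kappa<59$. Over these,
$$\sum\kappa^{-1}(1-\kappa/59)^2\approx2.93.$$
The number of curvatures below $\kappa$ is approximately $0.402\,\kappa^\delta$ (\cite{FS}), so the pole at $\delta$ contributes about $3.97$ to this sum. The difference is about $-1.04$, while Theorem \ref{main} gives $\zeta_\cP(1)-2\zeta_\cP(0)/59\approx-1.03$.
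\end{rem}

\section{Complex Schottky groups}\label{s5}

We now prove Theorem \ref{second}, and drop the notation of Sections \ref{s1}--\ref{s4}. Let $\Gamma$ and $X$ be as in the introduction, with $X$ not necessarily connected, and let $M=\Hy^3/\Gamma$.

\subsection{The scattering operator}

Fix a conformal metric on $X$, with curvature $K$, area form $dA$ and non-negative Laplacian $\Delta_X$. Near $X$, the hyperbolic metric takes the form $\rho^{-2}(d\rho^2+h_\rho)$, where $h_0$ is the chosen metric and $h_\rho$ has area form $(1-\frac12K\rho^2+O(\rho^4))dA$. The \emph{renormalized volume} $V$ is the constant term in the expansion of $\mathrm{vol}\{\rho>\e\}$ as $\e\to0$.

We use the following results of scattering theory (\cite{MM}, \cite{GuZ}, \cite{PP}, \cite{GZ}).
\begin{enumerate}
\item[(a)] The resolvent $R(\sigma)=(\Delta-\sigma(2-\sigma))^{-1}$, the Poisson operator $E(\sigma):C^\infty(X)\to C^\infty(M)$ and the scattering operator $S(\sigma)$ on $C^\infty(X)$ are meromorphic in $\sigma\in\C$. The first two are holomorphic at $\sigma=2$.
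\item[(b)] For $\sigma$ in a punctured neighborhood of $2$, the function $u=E(\sigma)f$ solves $\Delta u=\sigma(2-\sigma)u$. It has the form $\rho^{2-\sigma}u_1+\rho^\sigma u_2$, where $u_1,u_2$ are smooth up to $X$ and holomorphic in $\sigma$, with $u_1|_X=f$ and $u_2|_X=S(\sigma)f$.
\item[(c)] The operator $S(\sigma)$ is symmetric, and
\begin{gather*}
S(\sigma)S(2-\sigma)=I,\qquad E(2-\sigma)=E(\sigma)S(2-\sigma),\\
R(\sigma)-R(2-\sigma)=\frac{E(\sigma)E(2-\sigma)^t}{2\sigma-2}.
\end{gather*}
\item[(d)] Off the diagonal, the kernel of $S(\sigma)$ is smooth and meromorphic in $\sigma$. For $\re\sigma>2$, it equals $\frac{\sigma-1}\pi\sum_\gamma[z,\gamma w]^{-2\sigma}$.
\end{enumerate}

Let $X_1,\dots,X_l$ be the components of $X$, and $1_i$ their indicator functions. Let $u_i=E(2)1_i$ be the corresponding harmonic measures. We define a matrix $N$ by
$$N_{ij}:=2\pi\chi(X_i)\delta_{ij}+2\int_M\langle\nabla u_i,\nabla u_j\rangle.$$
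In the next lemma, the identification of the leading term is due to Graham and Zworski \cite{GZ}. The way we recover the volume goes back to Fefferman and Graham \cite{FG}; see also \cite{CQY}.

\begin{lem}\label{expansion}
The operator $A(s):=-4sS(2-s)$ is holomorphic at $0$. Its Taylor series $\Delta_X+sA_1+s^2A_2+\cdots$ satisfies
$$A_11=K,\qquad\int_{X_j}A_11_i\,dA=N_{ij},\qquad\int_XA_21\,dA=-4V.$$
\end{lem}

\begin{proof}
For $f\in C^\infty(X)$, a direct computation gives
\begin{align*}
(\Delta-s(2-s))(\rho^sf)&=\rho^{s+2}(\Delta_Xf+sKf)+O(\rho^{\re s+4}),\\
(\Delta-s(2-s))(\rho^{s+2}f)&=-4s\rho^{s+2}f+O(\rho^{\re s+4}).
\end{align*}
Put $T(s):=S(2-s)+(\Delta_X+sK)/(4s)$. By (b), uniformly for $s$ on a small circle around $0$,
\begin{equation}\label{poisson}
E(2-s)f=\rho^sf+\rho^2\Big(\frac{\rho^s-\rho^{-s}}{4s}(\Delta_X+sK)f+\rho^{-s}T(s)f\Big)+O(\rho^{5/2}),
\end{equation}
and this expansion may be differentiated by $\rho\partial_\rho$. Apart from $T(s)$ and the remainder, all terms are holomorphic at $0$. If $T(s)f$ had a pole with leading coefficient $f_*$, Cauchy's formula would give $\rho^2f_*=O(\rho^{5/2})$, which is absurd. So $T(s)$ is holomorphic at $0$, and \eqref{poisson} holds inside the circle by the maximum principle. We have
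$$A(s)=\Delta_X+sK-4sT(s).$$

At $s=0$, \eqref{poisson} gives $u_i=1_i+\rho^2T(0)1_i+O(\rho^{5/2})$. Since $\sum_iu_i=1$, we get $T(0)1=0$. Green's formula gives $\int_M\langle\nabla u_i,\nabla u_j\rangle=-2\int_{X_j}T(0)1_i\,dA$. Together with the Gauss--Bonnet formula, this proves the first two identities.

The function $u:=\partial_s(E(2-s)1)|_{s=0}$ satisfies $\Delta u=2$ and
$$u=\log\rho+\rho^2\big(\tfrac12K\log\rho+T'(0)1\big)+O(\rho^{5/2}).$$
Integrating $\Delta u$ over $\{\rho>\e\}$, we obtain
$$2\,\mathrm{vol}\{\rho>\e\}=\e^{-2}\mathrm{area}(X)+2\pi\chi(X)\log\e+2\int_XT'(0)1\,dA+o(1).$$
Hence $V=\int_XT'(0)1\,dA$. As $A_2=-4T'(0)$, the last identity follows.
\end{proof}

\subsection{The expansion at zero}

When $X$ is connected, let $\mu:=K\,dA/(2\pi\chi(X))$. Let $\mathsf g$ be the Green function defined by $\Delta_X\mathsf g(\cdot,w)\,dA=2\pi(\delta_w-\mu)$ and $\int_X\mathsf g(\cdot,w)\,d\mu=0$. For the Arakelov metric, $\mu$ is the canonical measure and $\mathsf g$ is the Arakelov Green function.

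\begin{thm}\label{kleinian}
If $N$ is invertible, then $P_{x,y}$ is holomorphic at $0$, and
$$P_{x,y}(0)=4\pi\sum_{i,j}(N^{-1})_{ij}\,u_i(x)u_j(y).$$
If $X$ is connected of genus $g$, then $P_{x,y}(0)=1/(1-g)$, and the expansion in Theorem \ref{second} (ii) holds for every conformal metric on $X$.
\end{thm}

\begin{proof}
By (a) and (c), $A(s)^{-1}=-S(s)/(4s)$ has a Laurent expansion $\sum_{j\geqslant-p}s^jB_j$ at $0$. We compare coefficients in the identity $A(s)A(s)^{-1}=I$. If $p\geqslant2$, then $\Delta_XB_{-p}=0$ and $\Delta_XB_{1-p}+A_1B_{-p}=0$. The first relation says that the range of $B_{-p}$ is spanned by the $1_i$. Integrating the second over each $X_j$ and using that $N$ is invertible, we get $B_{-p}=0$. So we may take $p=1$, and
\begin{equation}\label{laurent}
\Delta_XB_{-1}=0,\qquad\Delta_XB_0+A_1B_{-1}=I,\qquad\Delta_XB_1+A_1B_0+A_2B_{-1}=0.
\end{equation}
In the same way, the first two relations give $B_{-1}=\sum_{i,j}(N^{-1})_{ij}1_i\otimes1_j$.

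The resolvent kernel of $\Hy^3$ is $e^{-(\sigma-1)d}/(4\pi\sinh d)$. Hence $P_{x,y}(s)$ is the kernel of $2\pi(R(s)-R(s+2))$, in which the singularities on the diagonal cancel. By (c), this operator equals
$$2\pi\big(R(2-s)-R(2+s)\big)+\frac{4\pi s}{1-s}\,E(2-s)A(s)^{-1}E(2-s)^t.$$
The first term vanishes at $s=0$, and the second gives the stated value.

Assume now that $X$ is connected. Then $u_1=1$, and $N$ is the non-zero number $4\pi(1-g)$. Thus $P_{x,y}(0)=1/(1-g)$, and $B_{-1}$ has constant kernel $1/N$. The second relation in \eqref{laurent} gives $\Delta_XB_0(\cdot,w)\,dA=\delta_w-\mu$. We integrate the third over $X$, using Lemma \ref{expansion} and the symmetry of $A_1$. This gives $N\int_XB_0(\cdot,w)\,d\mu=4V/N$. Therefore
$$B_0(z,w)=\frac{\mathsf g(z,w)}{2\pi}+\frac{4V}{N^2}.$$
Finally, by (d),
$$\sum_{\gamma\in\Gamma}[z,\gamma w]^{-2s}=\frac{4\pi s}{1-s}A(s)^{-1}(z,w)=\frac{4\pi}N+s\Big(2\mathsf g(z,w)+\frac{16\pi V}{N^2}+\frac{4\pi}N\Big)+O(s^2),$$
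which is the required expansion.
\end{proof}

\begin{ex}\label{fuchsian}
Let $\Gamma$ be the Fuchsian group of a closed surface of Euler characteristic $\chi$, and let $r$ be the signed distance to its invariant plane. The harmonic measures are $(1\pm\tanh r)/2$, and each has Dirichlet energy $\pi|\chi|$. So $N$ has zero diagonal and off-diagonal entries $2\pi\chi$. Theorem \ref{kleinian} gives
$$P_{x,y}(0)=\frac{1-\tanh r(x)\tanh r(y)}{\chi}.$$
On the invariant plane this is the value $1/\chi$ of \cite{DR}. Off the plane it is not a topological invariant.
\end{ex}

\end{document}
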